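# Topology forces positive solutions beyond the critical Sobolev exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet problem for $\Delta u+u^p=0$ with $p>p_S=\frac{N+2}{N-2}$. We prove that every noncontractible smooth bounded domain in $\mathbb R^N$, $N\ge3$, carries positive solutions for all $p$ slightly above $p_S$. For $N\ge5$ we find an interval of supercritical exponents, depending only on $N$, in which every smooth bounded domain that is not simply connected carries infinitely many positive solutions.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge3$, be smooth, bounded and connected. We look for classical solutions of
$$\Delta u+u^p=0,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{P}$$

**Known results.** For $p\ge p_S$, Pohozaev's identity excludes solutions in star-shaped domains. Bahri and Coron [2] proved that (P) is solvable for $p=p_S$ if $\Omega$ has nontrivial reduced $\mathbb Z_2$-homology. Rabinowitz asked whether nontrivial topology also suffices for $p>p_S$ (see Brezis [4]). Passaseo [15] showed that it does not when $N\ge4$ and $p\ge\frac{N+1}{N-3}$: a solid torus is a counterexample.

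The existence results for $p>p_S$ require special geometry:

- For $p$ close to $p_S$, solutions exist in domains with small holes or with symmetries (del Pino–Felmer–Musso [7, 8], Pistoia–Rey [16], D'Aprile [5]). See [12] for a recent account.
- Del Pino and Wei [10] treat small spherical holes, for all $p$ outside a resonant sequence.
- Wei and Yan [18] find infinitely many solutions in certain symmetric domains at the higher critical exponents.
- Del Pino, Musso and Pacard [9] treat nonresonant $p$ just below $\frac{N+1}{N-3}$, given a suitable nondegenerate closed geodesic of $\partial\Omega$.
- Pacard, Pacella and Sciunzi [14] treat thin tubes around closed submanifolds, for radii outside a resonant set and $p$ subcritical in the codimension.

To my knowledge, no purely topological hypothesis was known to give a solution for any $p>p_S$. We prove two such results.

**Theorem 1.** *Let $N\ge3$ and let $\Omega$ be noncontractible. For every $j\ge1$ there is $\delta(\Omega,j)>0$ such that (P) has at least $j$ solutions for every $p\in(p_S,p_S+\delta(\Omega,j))$.*

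**Theorem 2.** *For each $N\ge5$ there is $\delta_N>0$, depending only on $N$, with the following property. If $p_S<p<p_S+\delta_N$ and $\Omega$ is not simply connected, then (P) has infinitely many solutions. More precisely, there is a sequence of solutions whose energies tend to infinity and which tend to zero locally uniformly away from a shortest noncontractible loop of $\overline\Omega$.*

Theorem 1 is a supercritical Bahri–Coron theorem, under a weaker topological hypothesis than that of [2]. Theorem 2 answers Rabinowitz's question affirmatively, on a fixed interval of exponents, for a class of domains that contains Passaseo's torus. In particular, it applies to tubes around any connected, non-simply connected closed submanifold, with no resonance condition on the radius. I do not know whether $p_S+\delta_N$ can be raised to $\frac{N+1}{N-3}$, or whether a uniform interval exists for $N=3,4$ or for all noncontractible domains.

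**Method and credits.** All our solutions are sums of bubbles. The reduced function in Section 3 comes from [3, 7]. The observation that the interaction of many bubbles beats their self-interaction comes from [2]. Reductions that are uniform in the number of bubbles appear in [11, 18].

For Theorem 1 we use a min-max scheme in which bubbles may disappear while their positions are remembered, and we show that many bubbles survive. For Theorem 2 we fix $p$ and build a closed necklace of many bubbles. It behaves like a string under tension, held open by the boundary.

## 2. A reduction uniform in the number of bubbles

Put
$$m=\frac2{p-1},\qquad \varepsilon=N-2-2m,\qquad e(u)=\frac12|\nabla u|^2-\frac{u_+^{p+1}}{p+1}.$$
Then $\varepsilon\downarrow0$ as $p\downarrow p_S$. The dilation $u\mapsto\rho^{-m}u(\cdot/\rho)$ preserves the equation and multiplies $\int e(u)$ by $\rho^\varepsilon$.

Fix a positive radial solution $U$ of $-\Delta U=U^{p_S}$ in $\mathbb R^N$, and set
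$$e_0=\frac1N\int U^{p_S+1},\qquad \kappa^2=\frac{2e_0\varepsilon}{N-2}.$$
The solutions $\varphi=O(U)$ of $-\Delta\varphi=p_SU^{p_S-1}\varphi$ are spanned by $Z_0=\frac{N-2}2U+z\cdot\nabla U$ and $Z_l=\partial_lU$, $1\le l\le N$ [17]. Let $Y_l$ be the product of $Z_l$ with a fixed nonzero smooth function that is nonnegative and supported in the unit ball.

Let $\mathcal O$ be a smooth bounded domain or $\mathbb R^N$. Write its Green function as $G(x,y)=\Gamma(x-y)-H(x,y)$, where $\Gamma$ is the fundamental solution of $-\Delta$. We also write $G$ for the Green operator. Let $d$ be the distance to $\partial\mathcal O$, and let $\langle y\rangle=1+|y|$. Set $\tau=\frac14$ for $N=3,4$ and $\tau=\frac54$ for $N\ge5$, so that $\tau<\frac{N-2}2$.

A finite or infinite configuration of centres $x_i\in\mathcal O$ and charges $\Lambda_i$ is **$K$-admissible** if
$$|x_i-x_j|\ge K^{-1}\ (i\ne j),\quad d(x_i)\ge K^{-1},\quad K^{-1}\le\Lambda_i\le K,\quad \sup_y\sum_i\langle y-x_i\rangle^{-\tau}\le K.$$
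In this section, constants and the terms $o(1)$ as $\varepsilon\to0$ depend only on $N$ and $K$.

Define $\mu_i$ by $\mu_i^{N-2-m}\int U^{p_S}=\kappa\Lambda_i$, and put
$$U_i=\mu_i^{-m}U\Big(\frac{\cdot-x_i}{\mu_i}\Big),\qquad Y_{il}=\mu_i^{-m-2}Y_l\Big(\frac{\cdot-x_i}{\mu_i}\Big),\qquad \phi^{(i)}(z)=\mu_i^m\phi(x_i+\mu_iz),$$
$$W=\sum U_i,\qquad V=G(-\Delta W),\qquad w=\sum\langle\cdot-x_i\rangle^{2-N},\qquad \|\phi\|=\sup_{\mathcal O}\frac{|\phi|}W.$$
Let $B_i=B(x_i,\frac1{4K})$. Everywhere we have $0\le V\le W$ and $W\ge c\kappa w$. Outside the balls $B_i$ we have $W\le C\kappa w$. In $B_i$, both $W$ and $V$ equal $U_i+O(\kappa)$, and $W\le CU_i$. For $A\ge1$ we call the balls $B(x_i,A\mu_i)$ the *cores* and denote their union by $\mathcal C_A$.

**Lemma 2.1.** *We have $\Gamma*W^p\le CW$ and $\Gamma*(W^p\mathbf 1_{\mathbb R^N\setminus\mathcal C_A})\le C(A^{-1}+\kappa^{p-1})W$.*

*Proof.* In $B_i$ we have $W^p\le C(-\Delta U_i)$. Also $U^{p_S}(z)\le CA^{-1}\langle z\rangle^{-N-1}$ for $|z|\ge A$. So $B_i$ contributes at most $CU_i$ to the first convolution and $CA^{-1}U_i$ to the second.

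Outside the balls, $W^p\le C\kappa^pw^{a+1}$ with $a=\frac4{N-2}$. Note that $a\tau<2$. We claim that $\Gamma*w^a\le C$.

If $a\le1$, the mean of $w$ on any ball of radius $R\ge1$ is at most $CR^{2-N+\tau}$. By Jensen's inequality the mean of $w^a$ is at most $CR^{-4+a\tau}$, and a dyadic sum gives the claim. If $a>1$, Hölder's inequality gives
$$w^a\le K^{a-1}\sum\langle\cdot-x_i\rangle^{-4+(a-1)\tau}\le C\sum\langle\cdot-x_i\rangle^{-2-\tau},$$
whose potential is at most $C\sum\langle\cdot-x_i\rangle^{-\tau}\le C$.

Finally, the triangle inequality gives
$$|x-y|^{2-N}\langle y-x_i\rangle^{2-N}\le C\langle x-x_i\rangle^{2-N}\big(|x-y|^{2-N}+\langle y-x_i\rangle^{2-N}\big).$$
Hence $\Gamma*w^{a+1}\le Cw\le CW/\kappa$. ∎

**Proposition 2.2.** *There is $\rho_0>0$ such that, for small $\varepsilon$ and each $K$-admissible configuration, the problem*
$$u=G\Big(u_+^p+\sum_{i,l}c_{il}Y_{il}\Big),\qquad \int Y_l\,(u^{(i)}-U)=0\quad\text{for all }i,l \tag{2.1}$$
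*has exactly one continuous solution with $\|u-V\|+|c|_\infty\le\rho_0$. It satisfies $\|u-V\|+|c|_\infty=o(1)$ and $u>0$. For bounded $\mathcal O$ it is a $C^1$ function of the configuration.*

*Proof.* Consider the linearization
$$\mathcal L(\phi,c)=\Big(\phi-G\big(pV^{p-1}\phi+\textstyle\sum c_{il}Y_{il}\big),\ \big(\int Y_l\phi^{(i)}\big)_{i,l}\Big).$$
Its analogue for the single bubble $U$ in $\mathbb R^N$, with $p=p_S$, is a compact perturbation of the identity. That analogue is injective: testing with the $Z_l$ gives $c=0$, and then nondegeneracy and the constraints give $\phi=0$. So it is invertible. It remains invertible, with a bound independent of large $A$, when the potential is cut off outside $B(0,A)$.

Let $\mathcal L_A$ be $\mathcal L$ with the potential cut off outside $\mathcal C_A$. By Lemma 2.1, $\|\mathcal L-\mathcal L_A\|\le C/A+o(1)$. The equation for $\mathcal L_A$ restricts to a closed system on the cores, and its solution there determines $\phi$ elsewhere. On the $i$-th core, the other cores and $H$ contribute $O(\kappa)=o(U_i)$. So for fixed $A$ this system differs by $o(1)$ from a direct sum of truncated single-bubble problems. Taking $A$ large and then $\varepsilon$ small gives $\|\mathcal L^{-1}\|\le C$.

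On the cores, $V^p/(-\Delta W)\to1$. Hence Lemma 2.1 gives $\|V-G(V^p)\|=o(1)$, and $V$ satisfies the constraints up to $o(1)$. By the same lemma, the nonlinear remainder has Lipschitz constant at most $C\rho^{\min(1,p-1)}$ on $\{\|\phi\|\le\rho\}$. The contraction principle and the implicit function theorem now apply.

For bounded $\mathcal O$, the function $u$ is positive on the cores and superharmonic outside them, so $u>0$. For $\mathcal O=\mathbb R^N$, positivity follows from $V=W$. ∎

Define the reduced energy and the stress tensor by
$$F=\kappa^{-2}\int_{\mathcal O}e(u),\qquad S=\kappa^{-2}\big(e(u)I-\nabla u\otimes\nabla u\big).$$
Put $g_i=\sum_lc_{il}Y_{il}$ and $R_i=\Lambda_i\partial_{\Lambda_i}F$. Differentiating $F$ and the constraints in (2.1) gives
$$\kappa^2\partial_{x_i}F=-\int g_i\nabla u,\qquad \kappa^2(N-2-m)R_i=-\int g_i\,\big(mu+(y-x_i)\cdot\nabla u\big).$$
For infinite configurations, these formulas define $\partial_{x_i}F$ and $R_i$. The matrix $(\int Y_lZ_{l'})$ is invertible. After rescaling and integrating by parts, we conclude that $\partial_{x_i}F=0=R_i$ if and only if $g_i=0$. **Thus critical points of $F$ give solutions of (P) in $\mathcal O$.**

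In $B_i$ we have $\kappa^2\operatorname{div}S=g_i\nabla u$ and the Pohozaev identity
$$\operatorname{div}\big(\kappa^2S(y-x_i)-mu\nabla u\big)=g_i\big(mu+(y-x_i)\cdot\nabla u\big)+\varepsilon e(u).$$
Off the cores, $\operatorname{div}S=0$. With $\nu$ the outer normal, we obtain
$$\partial_{x_i}F=-\int_{\partial B_i}S\nu,\qquad (N-2-m)R_i=\frac{\varepsilon}{\kappa^2}\int_{B_i}e(u)-\int_{\partial B_i}\Big(S(y-x_i)-\frac m{\kappa^2}u\nabla u\Big)\cdot\nu. \tag{2.2}$$

Now let $\varepsilon\to0$ along locally convergent configurations, with $\mathcal O$ fixed or exhausting $\mathbb R^N$. Centres at distance at least $R$ contribute at most $CR^{2-N+\tau}$ to $w$. Hence $u/\kappa\to\sum\Lambda_jG(\cdot,x_j)$ in $C^1_{\rm loc}$ away from the centres. Also $\int_{B_i}e(u)\to e_0$, by an integration by parts and dominated convergence. We evaluate the limiting fluxes in (2.2) on shrinking spheres and get
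$$\partial_{x_i}F\to-\Lambda_i\nabla h_i(x_i),\qquad R_i\to1-\Lambda_ih_i(x_i), \tag{2.3}$$
where
$$h_i=\sum_{j\ne i}\Lambda_jG(\cdot,x_j)-\Lambda_iH(\cdot,x_i).$$

Both theorems will use the following elementary device. Let $f$ be $C^1$ near a compact set $\mathcal A$. Suppose we are given finitely many *constraint functions* $\varphi_a$, each $C^1$ near a closed *active set* $\mathcal A_a\subset\mathcal A$, and a linear space $\mathcal V$ of smooth vector fields. Call $z\in\mathcal A$ **stationary** if there are multipliers $\lambda_0,\lambda_a\ge0$, not all zero, such that $\lambda_a=0$ unless $z\in\mathcal A_a$, and $\lambda_0df+\sum\lambda_ad\varphi_a$ annihilates $\mathcal V$ at $z$.

**Lemma 2.3.** *Suppose a compact set $\mathcal A'\subset\mathcal A$ contains no stationary point. Then some combination $X$ of fields in $\mathcal V$, with smooth coefficients, satisfies $Xf<0$ on $\mathcal A'$ and $X\varphi_a<0$ on $\mathcal A'\cap\mathcal A_a$ for all $a$.*

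*Proof.* At each point, Gordan's alternative gives such a field. It also works nearby, because the active sets are closed. Use a partition of unity. ∎

## 3. Proof of Theorem 1

Here $\mathcal O=\Omega$. For a finite configuration put
$$q(x,\Lambda)=\sum_{i<j}\Lambda_i\Lambda_jG(x_i,x_j)-\frac12\sum_i\Lambda_i^2H(x_i,x_i),\qquad \Psi=\sum_i\log\Lambda_i-q.$$
The space of configurations of a given size is connected. So (2.3) shows that, for suitable constants $C_\varepsilon$,
$$F-\Psi-C_\varepsilon\to0\quad\text{in }C^1_{\rm loc}. \tag{3.1}$$
A subscript $I$ on $q$, $\Psi$ or $F$ refers to the subconfiguration indexed by $I$.

### 3.1. Two preliminary lemmas

Let $\mathsf D_k\subset\overline\Omega{}^k$ be the set where two points coincide. Let $\widetilde\Omega$ be the universal cover of $\overline\Omega$, and let $\widetilde{\mathsf D}_k\subset\widetilde\Omega^k$ be the preimage of $\mathsf D_k$. After triangulating $\overline\Omega$, all these sets are polyhedra.

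**Lemma 3.1.** *If $\Omega$ is noncontractible, then $H_*(\widetilde\Omega^k,\widetilde{\mathsf D}_k;\mathbb Z)\ne0$ for every $k\ge2$.*

*Proof.* Let $j\ge1$ be minimal with $\pi_j(\overline\Omega)\ne0$. Represent a nonzero class by a family of based loops $\gamma_z$, where $z\in S^{j-1}$ if $j\ge2$ and there is a single loop if $j=1$. Lift the loops to paths starting at a point $y_0\in\widetilde\Omega$. The map
$$(z,\ 0\le s_2\le\dots\le s_k\le1)\mapsto(y_0,\gamma_z(s_2),\dots,\gamma_z(s_k))$$
defines a relative homology class $\sigma_k$.

First, $\sigma_2\ne0$. For $j=1$ it is a path joining different components of $\widetilde{\mathsf D}_2$. For $j\ge2$ it is the image of $[y_0]\times\alpha$, where $0\ne\alpha\in H_j(\overline\Omega)$ by the Hurewicz theorem. This class does not come from the diagonal, since its two projections differ.

For $k\ge3$ write $\widetilde{\mathsf D}_k=E\cup E'$. Here $E=\{y_1=y_2\}$, and $E'$ is the union of all the other sets $\{y_a=gy_b\}$, with $a<b$ and $g$ a deck transformation. Deck transformations act freely, so $(E,E\cap E')\cong(\widetilde\Omega^{k-1},\widetilde{\mathsf D}_{k-1})$. The connecting map
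$$H_*(\widetilde\Omega^k,\widetilde{\mathsf D}_k)\to H_{*-1}(\widetilde{\mathsf D}_k,E')\cong H_{*-1}(E,E\cap E')$$
retains only the face $s_2=0$, so it sends $\sigma_k$ to $\pm\sigma_{k-1}$. The lemma follows by induction. ∎

**Lemma 3.2.** *There is $k_1=k_1(\Omega)$ such that every critical point of $q$ with positive charges has at most $k_1$ centres.*

*Proof.* At such a point $h_i(x_i)=0$ and $\nabla h_i(x_i)=0$. So $\psi=\sum\Lambda_jG(\cdot,x_j)$ equals $\Lambda_i\Gamma(\cdot-x_i)+O(|\cdot-x_i|^2)$ near each pole. Kelvin transforms centred outside $\overline\Omega$ preserve this form.

We use the boundary argument of de Figueiredo, Lions and Nussbaum [6]. Given $z\in\partial\Omega$, invert in a small exterior ball of fixed radius tangent at $z$. The image domain lies in a ball tangent to it at $z$, and is uniformly convex near $z$. So there is $t_0>0$, independent of $z$, such that its caps at $z$ of height at most $t_0$ are convex and reflect into it, with $z$ reflected to an interior point.

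Suppose one of these closed caps contains a pole of the transform $\psi^*$, and take the smallest such cap. Let $\bar y$ denote the reflection of $y$ in its base. The function $\psi^*(\bar y)-\psi^*(y)$ is superharmonic in the open cap, nonnegative on its boundary, and positive at $z$. At a pole on the base the singular parts cancel, and the function vanishes to second order. This contradicts Hopf's lemma.

Hence all centres lie in a compact subset of $\Omega$ that does not depend on their number $k$. Taking extrema over this set gives
$$0=\sum_ih_i(x_i)\ge\big((k-1)\min G-\max H\big)\sum_j\Lambda_j,$$
which bounds $k$. ∎

### 3.2. A compactness lemma

Fix a compact deformation retract $\Omega_0=\{d\ge r_0\}$ of $\overline\Omega$. Fix an integer $b$ with $(b-1)\min G>\max H$, the extrema being taken over $\Omega_0\times\Omega_0$. Let $n>3k_1+1$ and $k=bn$. We shall prove:

$(*)$ *For all small $\varepsilon$, (P) has a solution with energy $je_0+o(1)$ for some integer $j\in[n-1,bn]$.*

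Theorem 1 follows by choosing several values of $n$ for which these intervals are disjoint.

For small $\eta>0$ put $L=\log(1/\eta)$ and $r=1/\log L$. Let $\chi(t)=t$ for $t\le1$ and $\chi(t)=1+\log t$ for $t\ge1$. Consider
$$\Psi^\eta=\sum_{i=1}^k\chi(\Lambda_i/\eta)-q\quad\text{on}\quad \mathcal A=\{|x_i-x_j|\ge r,\ d(x_i)\ge r,\ 0\le\Lambda_i\le\eta^{-k-2}\}.$$
The constraint functions are $\frac12|x_i-x_j|^2$, $-d(x_i)$ and $\Lambda_i$. They are active where $|x_i-x_j|=r$, $d(x_i)=r$ and $\Lambda_i=\eta^{-k-2}$, respectively. Let $\mathcal V$ be spanned by the fields $\partial_{x_i}$ and $\Lambda_i\partial_{\Lambda_i}$. With $\vartheta_i=\min(\Lambda_i/\eta,1)$, stationarity reads
$$\lambda_0\Lambda_i\nabla h_i(x_i)+\sum_j\lambda_{ij}(x_j-x_i)+\lambda_i\nabla d(x_i)=0, \tag{3.2}$$
$$\lambda_0\Lambda_ih_i(x_i)=\lambda_0\vartheta_i+\lambda_i'. \tag{3.3}$$
The multipliers $\lambda_{ij}=\lambda_{ji}$, $\lambda_i$ and $\lambda_i'$ are nonnegative.

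We use the following observation repeatedly.

**(E)** *Let $\mathsf C$ be a component of the graph whose edges are the pairs with $\lambda_{ij}>0$. Suppose that $\lambda_0\Lambda_i=0$ for all $i\in\mathsf C$, except possibly for one index $j$ with $d(x_j)>kr$. Then $\lambda_i=\lambda_{il}=0$ for all $i\in\mathsf C$ and all $l$.*

To see this, note that $\mathsf C$ has diameter at most $(k-1)r$. If there is an exceptional index, no boundary constraint is active on $\mathsf C$. Otherwise, sum (3.2) over $\mathsf C$. The vectors $\nabla d(x_i)$ that occur are almost parallel, so again all $\lambda_i=0$. In this case let $j\in\mathsf C$ be arbitrary. If $|\mathsf C|>1$, take $x_i$ in $\mathsf C$ farthest from $x_j$. Then $(x_l-x_i)\cdot(x_j-x_i)>0$ for all $l\in\mathsf C\setminus\{i\}$, which contradicts (3.2) at $i$. This proof does not use (3.2) at the exceptional index.

**Lemma 3.3.** *There is $K$ such that the following holds for small $\eta$. At every stationary point with $(n-1)L\le\Psi^\eta\le(k+2)L$, the set $I=\{i:\Lambda_i>0\}$ has at least $n-1$ elements, and $(x_i,\Lambda_i)_{i\in I}$ is $K$-admissible.*

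*Proof.* Take a sequence of such points with $\eta\to0$. It suffices to prove the conclusion along a subsequence. By (E) and (3.3) we have $\lambda_0\ne0$, so normalize $\lambda_0=1$. Discard every index whose charge and multipliers all vanish.

*Step 1: the centres stay away from $\partial\Omega$.* Suppose $\rho=\min d(x_i)=d(x_1)\to0$. Let $\mathsf C=\{i:|x_i-x_1|=O(\rho)\}$ and $\mathbf e=\nabla d(x_1)$. Since $\rho\ge r$, no edge leaves $\mathsf C$.

After rescaling by $\rho$, the domain tends to a half-space. For $i,j\in\mathsf C$, the rescaled $H$ tends to the potential of the reflected pole, so $-\partial_{\mathbf e}H(x_i,x_j)>0$. For $j\notin\mathsf C$, the boundary Harnack inequality shows that $G(\cdot,x_j)$, once normalized, tends to a positive harmonic function vanishing on the boundary of the half-space. Such a function is linear, so $\partial_{\mathbf e}G(x_i,x_j)>0$ for $i\in\mathsf C$.

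Sum the $\mathbf e$-components of (3.2) over $\mathsf C$. The terms with $\lambda_{ij}$ and the terms $\nabla\Gamma(x_i-x_j)$ with $i,j\in\mathsf C$ cancel. All remaining terms are nonnegative, so $\Lambda_i=\lambda_i=0$ on $\mathsf C$. By (E) these indices were discarded, a contradiction.

*Step 2: large charges are isolated.* Let $s=\max\Lambda_i>0$. Let $J$ be the set of indices with $\lim\Lambda_i/s>0$, and let $J'$ be the set of the other indices. Group the indices into clusters according to $\lim x_i$.

Suppose $j\in J$ is not alone in its cluster. Take $x_i$ in that cluster farthest from $x_j$, and let $\mathbf e$ be the unit vector from $x_i$ towards $x_j$. Every other point of the cluster satisfies $(x_l-x_i)\cdot\mathbf e>0$. Therefore
$$\partial_{\mathbf e}h_i(x_i)\ge s\,(c|x_i-x_j|^{1-N}-C)>0.$$
Then (3.2) shows that $i$ was discarded, a contradiction. Consequently $\nabla h_j(x_j)=0$ and $h_j(x_j)=O(s)$ for $j\in J$.

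*Step 3: small charges.* Let $s'=\sum_{J'}\Lambda_i$ and write $q=q_J+q_{J'}+q_\times$. By Steps 1 and 2, $q_\times$ is comparable to $ss'$. For a cluster $\mathsf C\subset J'$ and an index $i_0\in\mathsf C$, multiply (3.2) by $x_i-x_{i_0}$ and sum over $\mathsf C$. This gives
$$\sum_{i<j\text{ in }\mathsf C}\Big((N-2)\Lambda_i\Lambda_j\Gamma(x_i-x_j)+\lambda_{ij}|x_i-x_j|^2\Big)=o(ss').$$
Hence $q_{J'}=o(ss')$. Summing (3.3) over $J'$ and over $J$, we get
$$\Theta':=\sum_{J'}\vartheta_i=(1+o(1))q_\times,\qquad \Theta:=\sum_J(\vartheta_i+\lambda_i')=2q_J+q_\times. \tag{3.4}$$

*Step 4: $s$ is bounded.* Suppose $s\to\infty$. Then $\Theta\ge1$ and $q_\times=O(1)$. If all $\lambda_i'$ vanish, then $\Theta\le k$. Otherwise $s=\eta^{-k-2}$, and $\Psi^\eta\ge0$ gives $\Theta\le2q\le CL$. In both cases $\Theta=o(s^2)$.

At the point $(x_i,\Lambda_i/s)_{i\in J}$, the gradient of $q_J$ is $O(\Theta/s^2)$. So these points converge to a critical point of $q_J$, and $|J|\le k_1$ by Lemma 3.2. The function $q_J$ is real analytic, and it vanishes at the limit by homogeneity. Łojasiewicz's gradient inequality gives $|q_J|^\beta\le C|\nabla q_J|$ near the limit, for some $\beta<1$. Scaling back, we find $q_J=o(\Theta)$.

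Now (3.4) gives $\Theta=(1+o(1))\Theta'=O(1)$, and so $q=O(1)$. If $s=\eta^{-k-2}$, then $\Psi^\eta\ge(k+3)L-C$, which is excluded. Hence $\Theta=|J|$ and $\Theta'=|J|+o(1)$. It follows that $s'\ge c\eta$ and $ss'\le C$, so $s\le C/\eta$ and $s'\le C$. It also follows that at most $|J|$ indices in $J'$ have $\Lambda_i\ge\eta$. Therefore
$$\Psi^\eta\le2|J|L+|J|L+C\le3k_1L+C.$$
This contradicts $n-1>3k_1$.

*Step 5: conclusion.* For $j\in J$, (3.3) gives $\min(1/\eta,1/\Lambda_j)\le Cs$, so $s$ is bounded below. By (3.4), $\Theta'\le Cs'$. But $\vartheta_i/\Lambda_i\to\infty$ for every nonzero charge in $J'$. Hence $s'=0$ and $I=J$. Finally $\Psi^\eta=|I|L+O(1)$, so $|I|\ge n-1$. ∎

### 3.3. Proof of $(*)$

Fix a small $\eta$. The stationary points in Lemma 3.3 form a compact set. It splits into compact sets $\mathcal K_I$ according to the support $I$. Choose cutoffs $\zeta_I$, equal to $1$ near $\mathcal K_I$, with disjoint supports on which the $I$-subconfiguration is $2K$-admissible. Set
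$$f=\Psi^\eta+\sum_I\zeta_I\,(F_I-\Psi_I-C_{I,\varepsilon}).$$
By (3.1), $f\to\Psi^\eta$ in $C^1$ as $\varepsilon\to0$. Let $\mathcal A'=\mathcal A\cap\{(n-1)L\le f\le(k+2)L\}$.

For small $\varepsilon$, any stationary point of $f$ in $\mathcal A'$ is close to some $\mathcal K_I$. There, for $i\notin I$, we have $\partial_{\Lambda_i}f\ge\eta^{-1}-Cr^{2-N}>0$, so $\Lambda_i=0$. On this face $f$ locally equals $F_I$ plus a constant. By (E) all the constraint multipliers vanish, so $dF_I=0$. This gives the solution required in $(*)$.

It remains to show that $f$ has a stationary point in $\mathcal A'$. Suppose not, and let $X$ be given by Lemma 2.3. Write $\operatorname{sep}(x)=\min_{i\ne j}|x_i-x_j|$. There is $r'\in(r,2r)$ such that $\operatorname{sep}$ decreases along $X$ wherever $\operatorname{sep}\le r'$. The field
$$(\operatorname{sep}-r)\,(f-(n-1)L)\,X$$
generates a semiflow on $\mathcal A'$ that preserves the set of indices with $\Lambda_i>0$. Extend it by the identity where $\operatorname{sep}\le r$ or $f\le(n-1)L$. After a fixed finite time, every point satisfies
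$$\operatorname{sep}<2r\qquad\text{or}\qquad f\le(n-\tfrac12)L. \tag{3.5}$$

Split the indices into $b$ blocks of size $n$. Let $\Pi$ be the set of $\pi\in[0,1]^k$ with sum $1$ on each block. Then $\mathcal B=\Pi\times[\eta,1/\eta]$ is a topological ball, of dimension $l$ say. For $x\in\Omega_0^k\setminus\mathsf D_k$ and $(\pi,s)\in\mathcal B$, we have $\sum\pi_i=b$ and $\sum\pi_i^2\le b$. Therefore
$$2q(x,s\pi)\ge s^2\big((b^2-b)\min G-b\max H\big)\ge cs^2.$$
Where $f$ is defined, it follows that $f(x,s\pi)\le kL+C$, and that $f(x,s\pi)\le C$ for $s\in\{\eta,1/\eta\}$. So we can apply the deformation to the family $(x,s\pi)$, and its two ends stay fixed.

To a deformed charge vector $\Lambda$, associate its blockwise normalization $\pi'\in\Pi$ and the number $s'=b^{-1}\sum\Lambda_i$. Let $o=((\frac1n,\dots,\frac1n),1)\in\mathcal B$. Since supports are preserved, points starting in $\partial\mathcal B$ never reach $(\pi',s')=o$.

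If $(\pi',s')=o$, then all charges are at most $b$, and all charges in some block are at least $1/n$. If also $\operatorname{sep}\ge2r$, then
$$f\ge nL-C-Cr^{2-N}>(n-\tfrac12)L.$$
By (3.5), this does not happen at the final time. Hence the inclusion
$$(\Omega_0^k,\ \mathsf D_k\cap\Omega_0^k)\times(\mathcal B,\partial\mathcal B)\longrightarrow(\overline\Omega{}^k,\{\operatorname{sep}<2r\})\times(\mathbb R^l,\mathbb R^l\setminus\{o\})$$
is homotopic, as a map of pairs, to a map into the subspace. Lift the homotopy to universal covers. By the Künneth formula, the lifted inclusion of the first factors is zero in homology.

On the other hand, $(\Omega_0^k,\mathsf D_k\cap\Omega_0^k)\subset(\overline\Omega{}^k,\mathsf D_k)$ is a homotopy equivalence. Since $\mathsf D_k$ is a subpolyhedron and $r$ is small, some self-map of $\overline\Omega{}^k$, homotopic to the identity relative to $\mathsf D_k$, sends $\{\operatorname{sep}<2r\}$ into $\mathsf D_k$. Therefore $H_*(\widetilde\Omega^k,\widetilde{\mathsf D}_k)=0$. This contradicts Lemma 3.1 and proves Theorem 1. ∎

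## 4. Infinite chains

From now on $N\ge5$. In this section $\mathcal O=\mathbb R^N$. Fix a unit vector $\omega$, and define $\Lambda_*>0$ by $2\Lambda_*^2\sum_{j\ge1}\Gamma(j\omega)=1$. A **$\theta$-chain** is a configuration indexed by $\mathbb Z$ with
$$v_i:=x_{i+1}-x_i=(1+\alpha_i)\omega+\beta_i,\quad \beta_i\perp\omega,\quad \Lambda_i=\Lambda_*e^{t_i},\qquad |\alpha_i|,|\beta_i|,|t_i|\le\theta.$$
For $\theta\le\frac1{10}$, all $\theta$-chains are $K$-admissible for a constant $K=K(N)$, which we fix large.

Let $\varrho$ be the distance to the set of centres. Outside the balls $B_i$ we have $u\le C\kappa w\le C\kappa\varrho^{13/4-N}$. Since $(N-\frac{13}4)(p-1)>2$, gradient estimates give $|\nabla u|\le C\kappa\varrho^{9/4-N}$. Thus
$$|S|+\kappa^{-2}|e(u)|\le C\varrho^{-N-1/2}\qquad\text{outside }\textstyle\bigcup B_i. \tag{4.1}$$

Define the **tension** $T_i=\int_{\Pi_i}S\omega$, where $\Pi_i$ is the hyperplane orthogonal to $\omega$ through $\frac12(x_i+x_{i+1})$. By (2.2) and (4.1), $\partial_{x_i}F=T_{i-1}-T_i$. As $\varepsilon\to0$, the pair $(T_i,R_i)$ converges, uniformly in $i$ and in the chain, to
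$$T_i^0=-\sum_{j\le i<l}\Lambda_j\Lambda_l\nabla\Gamma(x_l-x_j),\qquad R_i^0=1-\Lambda_i\sum_{j\ne i}\Lambda_j\Gamma(x_i-x_j). \tag{4.2}$$
Indeed, recentre at $x_i$ and use the convergence leading to (2.3), together with (4.1). For finitely many charges, the flux of the limiting harmonic field equals $T_i^0$ by the divergence theorem. The infinite case follows by dominated convergence.

The map $(v,t)\mapsto(T^0,R^0)$ is smooth on a ball of $\ell^\infty$. It is the formal gradient of $\sum t_i-\sum_{j<l}\Lambda_j\Lambda_l\Gamma(x_l-x_j)$. Write $z=(\alpha,t)$, and let $\perp$ denote the component orthogonal to $\omega$. Expanding each pair term to second order gives
$$(T^0)^\perp=Q_+\beta+O(\theta^2),\qquad \Big(T^0\cdot\omega-\frac{N-2}2,\ R^0\Big)=-Q_-z+O(\theta^2). \tag{4.3}$$
Here $Q_\pm$ are symmetric convolution operators with summable kernels. To describe them, put $a_j=\Lambda_*^2\Gamma(j\omega)$, and let $\bar\alpha_{jl},\bar\beta_{jl}$ be the averages over $j\le i<l$. Then
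$$\langle Q_+\beta,\beta\rangle=(N-2)\sum_{j<l}a_{l-j}|\bar\beta_{jl}|^2,$$
$$\langle Q_-z,z\rangle=\sum_{j<l}a_{l-j}\Big[\big(t_j+t_l-(N-2)\bar\alpha_{jl}\big)^2+(N-2)\bar\alpha_{jl}^2\Big].$$

The kernel of $Q_+$ is nonnegative. Its diagonal entry is $m_0=(N-2)\sum a_j/j$, and its row sum is $(N-2)\sum a_j$. Since $\sum_{j\ge2}(j^{-3}-j^{-4})<\frac18$, we get
$$\|Q_+-m_0I\|_{\ell^\infty\to\ell^\infty}\le m_0/8. \tag{4.4}$$
The operator $Q_-$ is positive definite on $\ell^2$. This follows from the terms with $l-j\le2$ and the identity
$$2t_j=(t_{j-1}+t_j)+(t_j+t_{j+1})-(t_{j-1}+t_{j+1}).$$
By Wiener's lemma, $Q_-^{-1}$ also has a summable kernel.

**Lemma 4.1 (rigidity).** *There is $\theta_0=\theta_0(N)>0$ such that, for each small $\varepsilon$, there are constants $e_*>0$ and $T_*=\frac{N-2}2+o(1)$ with the following property. For every $\theta_0$-chain with $c=0$, the vector $v_i\equiv v$ is constant and $u$ is $v$-periodic. Moreover,*
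$$T_i=T_*|v|^{\varepsilon-2}v,\qquad \kappa^{-2}\int_{\rm period}e(u)=e_*|v|^\varepsilon.$$

*Proof.* We first show that $\mathcal F_\varepsilon:(v,t)\mapsto(T,R)\in\ell^\infty$ has second derivatives bounded independently of $\varepsilon$, on a fixed ball around the straight chain $(v,t)=(\omega,0)$. Mark the objects belonging to the straight chain by $*$.

Put $s_i=\mu_i/\mu_*=e^{t_i/(N-2-m)}$. Choose an even function $\zeta\in C_c^\infty(-\frac34,\frac34)$ whose integer translates sum to $1$. Choose $\psi\in C_c^\infty(B(0,\frac12))$ equal to $1$ on $B(0,\frac14)$. Define
$$\Phi(y)=y+\sum_i\zeta(y\cdot\omega-i)(x_i-i\omega)+\sum_i(s_i-1)\psi(y-i\omega)(y-i\omega),$$
$$s(y)=\sum_i\zeta(y\cdot\omega-i)s_i.$$
Near $i\omega$ we have $\Phi(y)=x_i+s_i(y-i\omega)$. Also $D\Phi-I$ is a bounded linear function of $(v_i-\omega,s_i-1)\in\ell^\infty$.

For $\tilde u=s^m\,u\circ\Phi$, problem (2.1) becomes the same problem for the straight chain, with $\Gamma(y-y')$ replaced by
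$$s(y)^m\,\Gamma(\Phi(y)-\Phi(y'))\,s(y')^{-m-2}\det D\Phi(y').$$
The quotient of this kernel by $\Gamma(y-y')$ is a smooth $L^\infty$-valued function of $(v,t)$, with uniform bounds. The map $\tilde u/W_*\mapsto\tilde u^p/W_*^p$ is smooth near the constant $1$. Lemma 2.1, the bound on $\mathcal L^{-1}$ and the implicit function theorem therefore bound two derivatives of $(\tilde u/W_*,c)$, uniformly on a fixed ball. By uniqueness, this solution is the one given by Proposition 2.2.

Outside the balls $B_i$ we have $W_*\le C\kappa\varrho^{3-N}$, and $(N-3)p>N-1$. Differentiating the integral equation shows that, there, $(\nabla u)\circ\Phi$ and its first two parameter derivatives are bounded by
$$C\int|y-y'|^{1-N}W_*^p(y')\,dy'\le C\kappa\varrho^{2-N}.$$
Since $\Pi_i=\Phi(\{y\cdot\omega=i+\frac12\})$, this bounds two derivatives of $T_i$. For $R_i$, use (2.2) on the image under $\Phi$ of a fixed small ball around $i\omega$. Integrate $\int|\nabla u|^2$ by parts, and use that the integral of $W_*^{p+1}$ over the fixed ball is bounded. This proves the bound on $D^2\mathcal F_\varepsilon$.

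Since $\mathcal F_\varepsilon\to(T^0,R^0)$ uniformly, the derivatives at the straight chain converge as well. By (4.3) their limit is invertible on $\ell^\infty$. So $\mathcal F_\varepsilon$ is injective on a ball of radius independent of $\varepsilon$. It takes the value $(\frac{N-2}2\omega,0)$ at one chain, which is $o(1)$-close to the straight one. By uniqueness, this *model chain* is invariant under the index shift and under rotations fixing $\omega$. It is therefore straight and periodic, with energy $e_0+o(1)>0$ per period.

A $\theta_0$-chain with $c=0$ has $R=0$ and constant tension $\frac{N-2}2\omega+O(\theta_0)+o(1)$. Problem (2.1) is covariant under rotations and dilations, and a dilation by $\rho$ multiplies the tension by $\rho^{\varepsilon-1}$. By (4.1), tilting $\Pi_i$ slightly does not change the flux. So a similarity close to the identity makes the tension equal to $\frac{N-2}2\omega$. For small $\theta_0$, the result must be the model chain. The formulas follow by scaling. ∎

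## 5. Proof of Theorem 2

The order of the choices matters. We first choose $\theta$ small, then a large number $D$ and an upper bound for $\varepsilon$. These depend only on $N$, and they determine $\delta_N$. Then we fix $\varepsilon$ and $\Omega$, and choose in turn $M$ large, $\eta$ small and $n$ large.

### 5.1. Broken geodesics

Dilate $\Omega$ so that the shortest noncontractible loops in $\overline\Omega$ have length $M$, a large integer. Write $\nu=-\nabla d$ near the boundary. As $M\to\infty$, the boundary becomes flat on balls of fixed radius, and
$$\nu(y)\cdot(y'-y)\le C_\Omega M^{-1}|y'-y|^2\qquad(y\in\partial\Omega,\ y'\in\overline\Omega).$$

We use the standard regularity theorem for geodesics with an obstacle [1, 13]. A constant-speed shortest path $\gamma$ in $\overline\Omega$ is $C^{1,1}$. Its acceleration vanishes in $\Omega$. Almost everywhere on the contact set, the acceleration is a nonnegative multiple of $\nu$, of size at most $C_\Omega|\gamma'|^2/M$.

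Conversely, let $\gamma:[0,1]\to\overline\Omega$ satisfy $\gamma''=\nu(\gamma)\mathfrak m$, where $\mathfrak m\ge0$ is a measure of mass at most $1$ on the contact set. For large $M$ and any path $\gamma+\zeta$ in $\overline\Omega$, integration by parts gives
$$\frac12\int|\gamma'+\zeta'|^2-\frac12\int|\gamma'|^2\ge[\gamma'\cdot\zeta]_0^1+\frac14\int|\zeta'|^2-|\zeta(0)|^2. \tag{5.1}$$
So $\gamma$ is the unique shortest path between its endpoints. In particular, shortest paths of length at most $3$ are unique, and they depend continuously in $C^1$ on their endpoints. Applying (5.1) in both directions shows that their length, when positive, is a $C^1$ function of the endpoints up to the boundary, with the usual first variation formula. We extend it to a $C^1$ function on a neighbourhood.

For $P=(P_a)_{a\in\mathbb Z/M}$, let $\ell_a$ be the intrinsic distance from $P_a$ to $P_{a+1}$. Put $\xi_a(P)=\ell_a-M^{-1}\sum_b\ell_b$. Let $\gamma_P$ be the broken geodesic through the $P_a$, with its $a$-th piece parametrized at constant speed on $[a,a+1]$. Define the compact set
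$$\mathcal P=\Big\{P:\ \sum\ell_a\le M+\eta,\ \ |\xi(P)|\le\eta,\ \ \gamma_P\text{ is noncontractible}\Big\}.$$

As $\eta\to0$, these loops subconverge, in $C^1$ on each piece, to shortest noncontractible loops. A shortest noncontractible loop $\gamma$ has curvature $O(1/M)$. It is isometrically embedded for the intrinsic metric, since a shortcut would produce a shorter noncontractible loop. Also $d\circ\gamma\ge0$ and $(d\circ\gamma)''=O(1/M)$ in a collar of the boundary, so $(d\circ\gamma)'=O(M^{-1/2})$ where $d\le10$.

Write $P_{a+1}-P_a=l_a\omega_a$ with $|\omega_a|=1$. For large $M$ and small $\eta$, every $P\in\mathcal P$ therefore has the following properties.

- **(G1)** The numbers $|l_a-1|$ and $|\omega_{a+1}-\omega_a|$ are at most $\theta^2$, and $|\gamma_P'-\omega_a|\le\theta^2$ on the $a$-th piece.
- **(G2)** Nonadjacent chords $[P_a,P_{a+1}]$ are at distance at least $\frac12$.
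- **(G3)** If $d(P_a)\le3$, there is a unit vector $\mathbf e\perp\omega_a$ with $|\nu-\mathbf e|\le\theta^2$ on $\overline\Omega\cap B(P_a,3)$.

### 5.2. Necklaces

We now work in $\mathcal O=n\Omega$, with centres $x_i$ indexed by $i\in\mathbb Z/Mn$. Call the centres $x_{an}$ *pins*, and put $P_a=x_{an}/n$. For $i\in I_a=\{an,\dots,an+n-1\}$ write
$$v_i=x_{i+1}-x_i=(l_a+\alpha_i)\omega_a+\beta_i,\qquad\beta_i\perp\omega_a,\qquad\Lambda_i=\Lambda_*e^{t_i}.$$
Then $\sum_{I_a}\alpha_i=0$ and $\sum_{I_a}\beta_i=0$. Let $\mathcal Z$ be the space of $Mn$-periodic sequences $z=(\alpha,t)$ with $\sum_{I_a}\alpha_i=0$ for all $a$. Let $\mathcal A$ be the compact set of configurations in $\mathcal O$ with
$$P\in\mathcal P,\qquad|\alpha_i|,|\beta_i|,|t_i|\le\theta,\qquad d(x_i)\ge D.$$

For large $n$ these configurations are $K$-admissible with $K=K(N)$. Indeed, by (G1) and (G2) the centres within distance $n/10$ of any point form part of a $2\theta$-chain, and the others contribute $O(Mn^{-1/4})$ to the admissibility sum. Estimate (4.1) holds up to $\partial\mathcal O$. Its constant depends only on $N$ where $\varrho\le n$, because the boundary is almost flat at that scale. Elsewhere it is independent of $n$.

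For $i\in I_a$, take the disc of radius $n/10$ orthogonal to $\omega_a$ and centred at $\frac12(x_i+x_{i+1})$. Let $T_i$ be the integral of $S\omega_a$ over the part of this disc in $\mathcal O$. On $\partial\mathcal O$ we have $S\nu=-\frac1{2\kappa^2}u_\nu^2\nu$. If $x_i$ is not a pin, the divergence theorem between consecutive discs gives
$$\partial_{x_i}F=T_{i-1}-T_i+f_i+O(n^{-5/2}),\qquad f_i=\frac1{2\kappa^2}\int u_\nu^2\,\nu,\qquad|f_i|\le Cd(x_i)^{-3/2}. \tag{5.2}$$
The integral is over the part of $\partial\mathcal O$ between the two discs. Both bounds follow from (4.1).

Recentre at $x_i$ and let $\varepsilon\to0$ and $D,n\to\infty$. The argument for (4.2) shows that $(T_i,R_i)$ approaches $(T^0,R^0)$ of the limiting infinite chain. This uses only admissibility, (G1), (G2) and the dimensional constant in (4.1), so it is uniform in $\Omega$. By (4.3) and (4.4), we can choose $\theta$, $D$ and the bound on $\varepsilon$, depending only on $N$, so that on $\mathcal A$, for $i\in I_a$,
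$$|T_i^\perp-m_0\beta_i|\le\frac{m_0\theta}7,\qquad\Big(T_i\cdot\omega_a-\frac{N-2}2,\ R_i\Big)=-(Q_-z)_i+O(\theta^2). \tag{5.3}$$
Here $\perp$ refers to $\omega_a$. We also require $2\theta\le\theta_0$ and $D^{-1/2}\le\theta^3$.

We will need a lower bound for the boundary force as well. We have $u\ge c\kappa$ on each $\partial B_j$, and $u$ is superharmonic outside the balls. Hence $u\ge c\kappa G(\cdot,x_i)$ there. For fixed $A$ and large $n$, it follows that
$$d(x_i)\le A\quad\Longrightarrow\quad\kappa^{-2}\int_{\partial\mathcal O\cap B(x_i,2A)}u_\nu^2\ge c(A)>0. \tag{5.4}$$

### 5.3. Stationary necklaces

We apply the notion of stationarity to $F$ on $\mathcal A$, with all vector fields allowed. The constraint functions are
$$\tfrac12|\beta_i|^2,\qquad-\tfrac12\alpha_i^2,\qquad-\tfrac12t_i^2,\qquad-d(x_i),\qquad-\tfrac n2|\xi(P)|^2.$$
Denote their multipliers by $\lambda_i^\beta,\lambda_i^\alpha,\lambda_i^t,\lambda_i,\lambda^\xi$. The first four are active where equality holds in the definition of $\mathcal A$. The last is active where $|\xi(P)|\ge\eta/2$. The inequality $\sum\ell_a\le M+\eta$ will be handled separately.

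Call a field *vertical* if it does not move the pins. Call a point *vertically stationary* if it is stationary for the vertical fields, after omitting the constraint functions that depend only on $P$.

**Lemma 5.1.** *At a vertically stationary point, $\lambda_0>0$ and $\lambda_i^\beta=\lambda_i^\alpha=\lambda_i^t=0$. If we normalize $\lambda_0=1$, then the sum of $|f_i|+\lambda_i$ over the non-pin indices of each $I_a$ is at most $C\theta$.*

*Proof.* For $i\in I_a$ put $\Sigma_i=\lambda_0T_i+\lambda_i^\beta\beta_i-\lambda_i^\alpha\alpha_i\omega_a$. Stationarity and (5.2) give
$$\Sigma_i-\Sigma_{i-1}=\lambda_0f_i+\lambda_i\nu(x_i)+O(\lambda_0n^{-5/2})\quad(i\ne an),\qquad\lambda_0R_i=\lambda_i^tt_i. \tag{5.5}$$

*Transverse part.* Fix $a$ and let $Z=\max_{I_a}|\Sigma_i^\perp|$. Take $\mathbf e$ from (G3). If (G3) does not apply, there are no boundary terms in (5.5), and we take any unit vector $\mathbf e\perp\omega_a$. Equation (5.5) has three consequences:

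1. The sequence $\Sigma_i\cdot\mathbf e$ is nondecreasing, up to a total error $O(\lambda_0n^{-3/2})$.
2. We have $\sum(\lambda_0|f_i|+\lambda_i)\le3Z+\lambda_0\theta^2$.
3. The component of $\Sigma_i$ orthogonal to $\mathbf e$ has oscillation at most $C\theta^2(Z+\lambda_0)$.

We claim that $Z\le\frac67m_0\lambda_0\theta$. Suppose not. Then $Z>0$ and $\lambda_0\theta\le CZ$, and (5.3) gives
$$|\Sigma_i^\perp-(m_0\lambda_0+\lambda_i^\beta)\beta_i|\le Z/6,\qquad(m_0\lambda_0+\lambda_i^\beta)\theta\le7Z/6. \tag{5.6}$$
For the second inequality, recall that $|\beta_i|=\theta$ if $\lambda_i^\beta>0$.

Since $\sum\beta_i=0$, each unit vector $\mathbf e'\perp\omega_a$ satisfies $\Sigma_i\cdot\mathbf e'\le Z/6$ for some $i$. By consequence 3, the component of $\Sigma_i^\perp$ orthogonal to $\mathbf e$ is then at most $Z/5$ for all $i$. So $|\Sigma_j\cdot\mathbf e|\ge0.9Z$ for some $j$. Assume that $\Sigma_j\cdot\mathbf e\ge0.9Z$. The other case is the same with the order of the indices reversed.

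By consequence 1, $\Sigma_{an}\cdot\mathbf e\le Z/5$. In particular boundary terms do occur, so (G3) applies. Let $i_0>an$ be the first index with $\Sigma_{i_0}\cdot\mathbf e\ge Z/2$. For $i_0\le i\le j$ we have $\Sigma_i\cdot\mathbf e\ge0.49Z$, so (5.6) gives $\beta_i\cdot\mathbf e\ge\theta/4$. By (G3), $d(x_{i+1})\le d(x_i)-\theta/5$. Thus
$$d(x_i)\ge D+(j+1-i)\theta/5\qquad(i_0\le i\le j).$$
For these indices $\lambda_i=0$, and (5.2) gives $\sum|f_i|\le C\theta^{-1}D^{-1/2}\le C\theta^2$. Summing (5.5) yields $0.4Z\le C\lambda_0\theta^2\le C\theta Z$, which is false for small $\theta$. This proves the claim.

If $\lambda_i^\beta>0$, then (5.3) gives $|\Sigma_i^\perp|>\frac67m_0\lambda_0\theta$. So all $\lambda_i^\beta$ vanish. Consequence 2 gives the stated bound on the forces. Consequence 3 shows that $\Sigma_i\cdot\omega_a$ has oscillation $O(\lambda_0\theta^2)$ on $I_a$.

Suppose $\lambda_0=0$. Then $\lambda_i=\lambda_i^t=0$, and $\lambda_i^\alpha\alpha_i$ is constant on $I_a$. This constant is zero because $\sum\alpha_i=0$. So all the multipliers vanish, which is not allowed. We may therefore take $\lambda_0=1$.

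*Longitudinal part.* Put $y_i=(\lambda_i^\alpha\alpha_i,\lambda_i^tt_i)$. The space $\mathcal Z^\perp$ consists of the sequences equal to a constant $(b_a,0)$ on each $I_a$. By (5.3), (5.5) and the oscillation bound,
$$Q_-z+y-h\in\mathcal Z^\perp\qquad\text{for some $h$ with }\|h\|_\infty\le C\theta^2.$$
Since $Q_-$ is positive definite, there is $z^*\in\mathcal Z$ with $Q_-z^*=h+(b_a,0)$ for some constants $b_a$. Apply $Q_-^{-1}$, whose kernel is summable, and average the first component over $I_a$. As $n\to\infty$, this gives
$$0=\hat m\,b_a+O(\|h\|_\infty)+o(1)\max_{a'}|b_{a'}|,$$
where $\hat m>0$ is the first diagonal entry of the symbol of $Q_-^{-1}$ at frequency zero. Hence $\|z^*\|_\infty\le C\theta^2<\theta$. Now
$$\langle Q_-(z-z^*),z-z^*\rangle+\langle y,z-z^*\rangle=0.$$
The first term is nonnegative. Wherever a component of $y$ is nonzero, the same component of $z$ has the same sign and modulus $\theta$. So the second term is positive unless $y=0$. ∎

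Put $\mathcal E(P)=e_*\sum_a\ell_a^\varepsilon$.

**Lemma 5.2.** *Consider vertically stationary points with $n\to\infty$ whose rescaled pins converge to $P$. Along a subsequence,*
$$\frac{x_{\lfloor ns\rfloor}}n\to\gamma_P(s)\ \text{ uniformly},\qquad T_{\lfloor ns\rfloor}\to T_*\ell_a^{\varepsilon-2}\gamma_P'(s)\ \text{ a.e. on }(a,a+1),\qquad\frac Fn\to\mathcal E(P).$$
*Moreover, the limit of the measures $\sum(|f_i|+\lambda_i)\delta_{i/n}$ has no atom in $(a,a+1)$.*

*Proof.* Along a subsequence, the rescaled polygons converge to a Lipschitz loop $\gamma$ in $\overline\Omega$. By Lemma 5.1 and Helly's theorem, the tensions converge on $(a,a+1)$ to a function $T$ of bounded variation. Let $\mathfrak m$ be the limit of the measures in the statement. By (4.1), boundary points at distance at least $cn$ from $x_i$ contribute $O(n^{-3/2})$ to $f_i$. So $\mathfrak m$ is carried by the contact set of $\gamma$, and $T'=\nu(\gamma)\mathfrak m$.

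By Lemma 5.1 and (5.4), for each $A$ the number of indices with $d(x_i)\le A$ stays bounded. Thus, for all but $o(n)$ indices, the distances from $x_i$ to the boundary and to the pins tend to infinity. Near such an index $\partial_{x_j}F=0=R_j$, so $g_j=0$.

Recentred at such indices, $u$ subconverges in $C^1_{\rm loc}$ to an entire solution with $|u-W|\le\rho_0W$, where $W$ belongs to a $2\theta$-chain. The difference $u-\Gamma*u^p$ is harmonic and $O(W)$, so it vanishes. The limit is therefore the solution of (2.1) for that chain, with $c=0$. Lemma 4.1 and (4.1) give
$$T_i=T_*|v_i|^{\varepsilon-2}v_i+o(1).$$
They also show that the Voronoi cell of $x_i$ contributes $e_*|v_i|^\varepsilon+o(1)$ to $F$. Every other cell contributes $O(1)$.

Since $\varepsilon<1$, the map $v\mapsto|v|^{\varepsilon-2}v$ is a homeomorphism of $\mathbb R^N\setminus\{0\}$. So $v_{\lfloor ns\rfloor}\to\gamma'(s)$ in measure, and
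$$T=T_*|\gamma'|^{\varepsilon-2}\gamma',\qquad F/n\to e_*\int|\gamma'|^\varepsilon.$$

At a contact time $s\in(a,a+1)$ we have $T(s-)\cdot\nu\ge0\ge T(s+)\cdot\nu$, because $\gamma$ stays in $\overline\Omega$. But the jump of $T$ at $s$ is $\mathfrak m(\{s\})\nu$. Hence $\mathfrak m$ has no atoms in $(a,a+1)$, and $T\cdot\nu=0$ at contact times. Therefore $|T|$ and $|\gamma'|$ are constant on $(a,a+1)$. So $\gamma''$ equals $\nu$ times a nonnegative measure of mass at most $C\theta\le1$. By (5.1), $\gamma=\gamma_P$. ∎

**Lemma 5.3.** *For large $n$, every stationary point is a critical point of $F$.*

*Proof.* Take stationary points with $n\to\infty$, and restrict the stationarity relation to vertical fields. Either $\lambda_0$ and all the multipliers that remain are zero, or Lemmas 5.1 and 5.2 apply. In both cases $\lambda_i^\alpha=\lambda_i^\beta=\lambda_i^t=0$. We cannot have $\lambda_0=\lambda^\xi=0$, since then all $\lambda_i$ would vanish too. Normalize $\lambda_0+\lambda^\xi=1$, and pass to limits of $P$, $\lambda_0$ and $\lambda^\xi$.

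For the limiting values, set
$$\sigma_a=\lambda_0T_*\ell_a^{\varepsilon-1}-\lambda^\xi\xi_a.$$
Let $\omega^-$ and $\omega^+$ be the incoming and outgoing unit tangents of $\gamma_P$ at $P_a$. The gradient of $\frac12|\xi|^2$ with respect to $P_a$ is $\xi_{a-1}\omega^--\xi_a\omega^+$.

Sum the stationarity equations for $x_i$ over $|i-an|\le\rho n$. Evaluate $\sum\partial_{x_i}F$ as in (5.2), by the divergence theorem on a tube of radius $\rho n$. Let $n\to\infty$, and then let $\rho\to0$ along values for which the end tensions converge. We obtain
$$\sigma_a\omega^+-\sigma_{a-1}\omega^-=\mathfrak m_a\,\nu(P_a). \tag{5.7}$$
Here $\mathfrak m_a\ge0$ is the total boundary force concentrating at $P_a$, that is, $\lambda_0$ times the boundary integral plus the multipliers $\lambda_i$. The right side is zero if $P_a\in\Omega$.

By (G1) and (G3), the vectors $\omega^\pm$ are close to each other, and they are almost tangent to the boundary if $P_a\in\partial\Omega$. So (5.7) shows that $\sigma_{a-1}$ and $\sigma_a$ have the same sign or both vanish. Since $\sum\sigma_a\ge0$, all $\sigma_a$ are nonnegative.

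At a boundary point $\omega^-\cdot\nu\ge0\ge\omega^+\cdot\nu$. So the normal component of (5.7) forces $\mathfrak m_a=0$. Consequently all the $\sigma_a$ are equal. The function $\ell\mapsto\lambda_0T_*\ell^{\varepsilon-1}-\lambda^\xi\ell$ is strictly decreasing, so all the $\ell_a$ are equal. Thus $\xi=0$ in the limit.

For large $n$ the last constraint is therefore inactive, and $\lambda_0=1$. The limiting boundary force has no atoms, either at the pins or between them. By (5.4), $\min_id(x_i)\to\infty$. Hence all $\lambda_i$ vanish, and $dF=0$. ∎

### 5.4. Existence of a critical point

Put $\delta=e_*\varepsilon\eta/8$. On the part of $\mathcal P$ where $\sum\ell_a=M+\eta$, we have
$$\mathcal E=e_*\big(M+\varepsilon\eta+O(\eta^2)\big)>e_*M+4\delta \tag{5.8}$$
for small $\eta$. By Lemma 5.2, for large $n$ every vertically stationary point satisfies $|F/n-\mathcal E|<\delta/2$.

Suppose that $n$ is large and $F$ has no critical point in $\mathcal A$.

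*The flow.* Lemmas 2.3 and 5.3 give a field $X_1$ on $\mathcal A$. Lemma 2.3 also gives a vertical field $X_2$ on $\{|F/n-\mathcal E|\ge\delta/2\}$. Let $X$ be a Lipschitz convex combination of the two that equals $X_1$ where $|F/n-\mathcal E|\le\delta/2$ and equals $X_2$ where $|F/n-\mathcal E|\ge\delta$.

Then $XF<0$, and $X$ preserves the inequalities $|\beta_i|\le\theta$ and $d(x_i)\ge D$. Along $X$, the quantity $|\xi|$ is nondecreasing where $|\xi|\ge\eta/2$. For some $\theta'\in(0,\theta)$, the quantity $\|z\|_\infty$ is nondecreasing where $\|z\|_\infty\ge\theta'$. Consider the flow of
$$(\theta-\|z\|_\infty)\,(\eta-|\xi|)\,X.$$
A trajectory can leave $\mathcal A$ only through the face $\sum\ell_a=M+\eta$. The set
$$\mathcal N=\{\|z\|_\infty\ge\theta'\}\cup\{|\xi|\ge\eta/2\}$$
is forward invariant. Outside $\mathcal N$, the function $F$ decreases at a rate bounded away from zero.

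*The initial family.* Let $\mathcal D$ be the ball of pairs $(\hat\xi,z)\in\mathbb R^M\times\mathcal Z$ with $\sum\hat\xi_a=0$, $|\hat\xi|\le\frac34\eta$ and $\|z\|_\infty\le\theta$. Let $\gamma$ be a shortest noncontractible loop, parametrized by arclength. Fix, independently of $n$, a smooth map $\iota:\overline\Omega\to\Omega$ sufficiently $C^1$-close to the identity. Put
$$s_0=0,\qquad s_{a+1}=s_a+1+\hat\xi_a,\qquad P_a=\iota(\gamma(s_a)).$$
Then $P\in\mathcal P$ and $|\xi(P)-\hat\xi|<\eta/8$. By concavity of $\ell^\varepsilon$, we also have $\mathcal E(P)\le e_*M+\delta$.

The arc of $n\,\iota\circ\gamma$ from $nP_a$ to $nP_{a+1}$ is a graph over its chord, with slope $O(\theta^2)$. Place the centres on it so as to realize the prescribed $\alpha_i$, and give them the prescribed $t_i$. Then $|\beta_i|<\theta$ and $d(x_i)\ge cn\ge D$. This defines a continuous map $\mathcal D\to\mathcal A$ that sends $\partial\mathcal D$ into $\mathcal N$.

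*The contradiction.* Along a trajectory, $P$ moves only at times when $|F/n-\mathcal E|\le\delta$. Compare the first and last such times up to any given time. Since $F$ is nonincreasing, trajectories from the initial family satisfy
$$\mathcal E\le\mathcal E|_{\text{time }0}+2\delta\le e_*M+3\delta.$$
By (5.8), they stay in $\mathcal A$ forever. So after a fixed finite time they all lie in $\mathcal N$.

At each time, consider the map on $\mathcal D$ given by the coordinates $(\xi(P),z)$ of the deformed configuration. It never vanishes on $\partial\mathcal D$, and it has degree one at time zero. At the final time it has no zero at all. This is a contradiction.

Hence, for every large $n$, the function $F$ has a critical point in $\mathcal A$. It gives a solution $u$ of (P) in $n\Omega$, and $u_n(x)=n^mu(nx)$ solves (P) in $\Omega$. By Lemma 5.2, the energy of $u_n$ satisfies
$$n^{-\varepsilon}\kappa^2F\ge c\,n^{1-\varepsilon}\to\infty.$$
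So there are infinitely many solutions.

At a fixed distance from the rescaled centres, $u_n\le Cn^{m+3-N}\to0$. By Lemma 5.2, these centres approach the loops $\gamma_P$ with $P\in\mathcal P$. Letting $\eta\to0$ along a diagonal sequence gives solutions that concentrate along a shortest noncontractible loop. Undoing the dilation of Section 5.1 completes the proof of Theorem 2. ∎
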